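# Finite-time loss of a phase in the viscous two-fluid model, and cavitation in compressible Navier–Stokes flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth solutions of the three-dimensional viscous two-fluid model with common pressure in which both phases are initially present everywhere and one phase vanishes at a point in finite time. Its velocity becomes unbounded, while the pressure stays bounded above and below. The result holds with or without capillarity, for all adiabatic exponents, and with arbitrarily small energy. The one structural assumption is that the viscosities of the vanishing phase satisfy $\lambda>2\mu$. The same proof produces interior vacuum in finite time, from smooth uniformly positive density, for the compressible Navier–Stokes and Navier–Stokes–Korteweg equations with viscosities proportional to the density.

## 1. Introduction

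The generic two-fluid model on $\mathbb R^3$ is
$$
\begin{aligned}
&\partial_tR^\pm+\operatorname{div}(R^\pm\mathbf u^\pm)=0,\\
&R^\pm(\partial_t+\mathbf u^\pm\!\cdot\nabla)\mathbf u^\pm+\alpha^\pm\nabla P
=\operatorname{div}\big(\alpha^\pm(2\mu^\pm\mathbb D\mathbf u^\pm+\lambda^\pm\operatorname{div}\mathbf u^\pm I)\big)+\sigma^\pm R^\pm\nabla\Delta R^\pm,\\
&R^\pm=\alpha^\pm\rho^\pm,\qquad \alpha^++\alpha^-=1,\qquad P=(\rho^+)^{\Gamma^+}=(\rho^-)^{\Gamma^-}.
\end{aligned}\tag{1.1}
$$
Here $\mathbb D$ is the symmetric gradient, $\Gamma^\pm\ge1$, $\mu^\pm>0$, $2\mu^\pm+3\lambda^\pm\ge0$ and $\sigma^\pm\ge0$. The system degenerates where a phase drops out. We ask whether this can happen to a smooth solution in which both phases are initially present.

The corresponding question for one fluid is whether vacuum can form. We study it for
$$
\partial_t\rho+\operatorname{div}(\rho\mathbf u)=0,\qquad
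\rho(\partial_t+\mathbf u\cdot\nabla)\mathbf u+\nabla\rho^\Gamma=\operatorname{div}\big(\rho(2\mu\mathbb D\mathbf u+\lambda\operatorname{div}\mathbf u\,I)\big)+\sigma\rho\nabla\Delta\rho .\tag{1.2}
$$

### Known results

For variants of (1.1) with density-dependent viscosities, global weak solutions were constructed by Bresch–Desjardins–Ghidaglia–Grenier [2] and, in one dimension, by Bresch–Huang–Li [3]. Global strong solutions near equilibrium are known with capillarity [7, 15] and without it [17, 19]. Most recently, Wu–Wu–Zhang [18] proved global existence for (1.1) with $\sigma^\pm>0$ assuming only that $(R_0^\pm-1,\mathbf u_0^\pm)$ is small in $H^3\times H^2$.

For one fluid, smooth solutions can implode, meaning that the density becomes infinite. This is due to Merle–Raphaël–Rodnianski–Szeftel [16]; see also [4]. For two identical phases without capillarity, these solutions solve (1.1) with $\alpha^\pm\equiv\frac12$. Implosion also occurs when the viscosities are proportional to a small power of the density [5, 8].

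Vacuum formation is excluded in one dimension with constant viscosity by Hoff–Smoller [11]. For (1.2) with $\lambda=\sigma=0$ and a range of $\Gamma$, Chen–Zhang–Zhu [6] proved that large spherically symmetric solutions are global and never cavitate. For viscosities that are superlinear powers of the density, Huang–Li [12] produced vacuum on the boundary of a ball.

To my knowledge, there was no previous example of loss of a phase for (1.1), or of interior vacuum formation for (1.2), from smooth nondegenerate data.

### New results

For $\lambda>2\mu>0$, put
$$
G_*=\frac{6(\lambda+2\mu)}{\lambda-2\mu}>6,\qquad c=\frac12+\frac12\sqrt{\frac{G_*-5}{G_*+3}}\in\Big(\frac23,1\Big).\tag{1.3}
$$

**Theorem 1.** *Suppose $\lambda^+>2\mu^+$, and define $G_*,c$ from $(\mu^+,\lambda^+)$. Let $\bar R^\pm>0$, $\varepsilon>0$ and $0\le\vartheta<\frac12$. There are spherically symmetric data with*
$$
(R_0^\pm-\bar R^\pm,\mathbf u_0^\pm)\in C_c^\infty,\qquad \inf R_0^\pm>0,\qquad \|R_0^\pm-\bar R^\pm\|_{H^{1+\vartheta}}+\|\mathbf u_0^\pm\|_{H^\vartheta}\le\varepsilon,
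$$
*whose smooth solution of (1.1) has a finite lifespan $T$ and the following properties.*

1. *On $[0,T)\times\mathbb R^3$, $R^+$ is bounded, and $R^-,\rho^\pm,P$ lie between two positive constants.*
2. *In a fixed neighbourhood of the origin, $\alpha^+(t,x)\simeq R^+(t,x)\simeq\big(|x|+(T-t)^c\big)^{G_*}$.*
3. *$\|\mathbf u^+(t)\|_{L^\infty}\simeq(T-t)^{c-1}$, and $(T-t)\operatorname{div}\mathbf u^+(t,0)\to cG_*$ as $t\to T$.*

**Theorem 2.** *Let $\lambda>2\mu>0$, $\Gamma\ge1$ and $\sigma\ge0$. All the assertions of Theorem 1 about $(R^+,\mathbf u^+)$ hold for a solution $(\rho,\mathbf u)$ of (1.2).*

The space $H^{3/2}\times H^{1/2}$ is critical for the scaling of these systems. Thus, when $\lambda^+>2\mu^+$, the smallness hypothesis of [18] can be neither removed nor weakened to supercritical Sobolev smallness. In particular, small energy does not suffice.

The condition $\lambda>2\mu$ says that the bulk viscosity exceeds $8/3$ times the shear viscosity. Remark 2.2 shows that it is the threshold for this mechanism. We do not claim that the blow-up is stable, or that every singularity is excluded when $\lambda\le2\mu$.

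### Method

A weighted version of the Bresch–Desjardins effective velocity [1] is almost conserved along particle paths. This forces the density to stay near a fixed profile at a scale $\ell(t)$. After division by the associated velocity profile, the velocity solves a perturbed heat equation in an effective dimension $d>5$. Following its caloric polynomial of degree two gives $\ell\simeq(T-t)^c\ll\sqrt{T-t}$.

Selecting such a rate through an outer eigenfunction is an idea of Herrero–Velázquez [10]. We close the argument with weighted high-order energy estimates and Brouwer's theorem, in the spirit of [16].

## 2. Structure of the equations

### 2.1. A common form

For $i=1,2$, write $\phi_i=\ln R_i$, $\bar\phi_i=\ln\bar R_i$, $D_i=\partial_t+\mathbf u_i\cdot\nabla$ and
$$S_i\mathbf u=\frac{2\mu_i\mathbb D\mathbf u+\lambda_i\operatorname{div}\mathbf u\,I}{2\mu_i+\lambda_i}.$$
We treat the system
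$$
\begin{aligned}
&D_i\phi_i+\operatorname{div}\mathbf u_i=0,\qquad D_i\mathbf u_i=\operatorname{div}(m_iS_i\mathbf u_i)+m_i(S_i\mathbf u_i)\nabla\phi_i+\boldsymbol\Pi_i,\\
&\boldsymbol\Pi_i=-\nabla\pi_i-A_iR_i^{\Gamma-1}\nabla\phi_i+\sigma_i\nabla\Delta R_i .
\end{aligned}\tag{2.1}
$$
Here $A_1\ge0$, $A_2=0$, $\Gamma\ge1$, and $m_i>0$ and $\pi_i$ are smooth functions of $(R_1,R_2)\in[0,\infty)\times(0,\infty)$.

In (1.1), the relation $R^+P^{-1/\Gamma^+}+R^-P^{-1/\Gamma^-}=1$ defines a smooth positive function $P$ on this set. Hence (1.1) has the form (2.1), with phase 1 the $+$ phase and
$$m_i=(2\mu_i+\lambda_i)/\rho_i,\qquad d\pi_i=dP/\rho_i,\qquad A_i=0.$$
For (1.2), take $m_i=2\mu+\lambda$, $\pi_i=0$ and $A_1=\Gamma$, with an uncoupled second phase at rest.

We use the standard local theory for such systems; see [9, 13] and [18, Proposition 3.1]. Data with $(\phi_i-\bar\phi_i,\mathbf u_i)\in H^\infty$ have a unique maximal $H^\infty$ solution. It depends continuously on the data, and it continues while its $H^6$ norm stays bounded. The underlying a priori estimate, for any $\sigma_i\ge0$, is the case $W=1$ of the next lemma. Uniqueness preserves spherical symmetry.

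### 2.2. An energy inequality

Fix a phase and omit its index. We write $\|\cdot\|$ for the $L^2(\mathbb R^3)$ norm. For $n\ge1$ and a smooth weight $W>0$, set
$$U=\nabla^n\mathbf u,\qquad \Phi=\nabla^n\phi,\qquad b=|\nabla\ln W|+|\nabla^2\ln W|^{1/2}.$$
Let $\mathcal N$ be the collection of the three tensors
$$
[\nabla^n,m]S\mathbf u,\qquad
\nabla^{n-1}\big(m(S\mathbf u)\nabla\phi-\mathbf u\cdot\nabla\mathbf u-\nabla\pi-AR^{\Gamma-1}\nabla\phi\big),\qquad
\sigma\operatorname{div}\big([\nabla^n,R]\nabla\phi\big).
$$

**Lemma 2.1.** *We have*
$$
\frac12\frac d{dt}\|W\Phi\|^2=\int W^2\Big[\big(D\ln W+\tfrac12\operatorname{div}\mathbf u\big)|\Phi|^2-\Phi\cdot\big([\nabla^n,\mathbf u\cdot\nabla]\phi+\operatorname{div}U\big)\Big]\tag{2.2}
$$
*and*
$$
\begin{aligned}
\frac12\frac d{dt}\int W^2&\big(|U|^2+\sigma R|\nabla\Phi|^2\big)+c_0\|W\nabla U\|^2\\
\le{}&C_0\Big(\|W\mathcal N\|^2+\|W(b+|\nabla m|)U\|^2+\sigma^2\|WbR\nabla\Phi\|^2\Big)+\int WW_t|U|^2\\
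&+\sigma\int W^2R\Big(|\nabla\Phi|^2D\ln W-\nabla\Phi\cdot[\nabla^{n+1},\mathbf u\cdot\nabla]\phi\Big).
\end{aligned}\tag{2.3}
$$
*The constants $c_0,C_0>0$ depend only on $\mu,\lambda$ and upper and lower bounds for $m$. They do not depend on $n$.*

*Proof.* Differentiating the continuity equation gives (2.2).

The expression $U_t-\operatorname{div}(mSU)-\sigma\nabla\operatorname{div}(R\nabla\Phi)$ is a sum of first derivatives of the three tensors in $\mathcal N$. Test it against $W^2U$ and integrate by parts. For the viscous term, apply $\int SV:\nabla V\ge\frac{\mu}{2\mu+\lambda}\|\nabla V\|^2$ to $V=\sqrt m\,WU$.

Next, test $D\nabla\Phi+\nabla\operatorname{div}U=-[\nabla^{n+1},\mathbf u\cdot\nabla]\phi$ against $\sigma W^2R\nabla\Phi$. The leading capillary terms cancel, leaving $\sigma\int R\nabla\Phi\cdot[\nabla\operatorname{div},W^2]U$. Since $|[\nabla\operatorname{div},W^2]U|\le CW^2(b|\nabla U|+b^2|U|)$, Young's inequality gives (2.3). ∎

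### 2.3. An almost conserved quantity

From now on solutions are spherically symmetric, and unindexed quantities refer to phase 1. Write
$$
r=|x|,\quad \mathbf u=u\frac xr=fx,\quad \boldsymbol\Pi=\Pi\frac xr,\quad \psi=\phi_r,\quad k=\frac{2\lambda}{2\mu+\lambda},\quad \kappa=\frac{k-1}3 .
$$
The assumption $\lambda>2\mu$ means $1<k<2$. The equations give
$$
Du=m(\operatorname{div}\mathbf u)_r+(m\psi+m_r)(u_r+kf)+\Pi,\qquad D\psi=-(\operatorname{div}\mathbf u)_r-u_r\psi .\tag{2.4}
$$
Thus $w=\psi+u/m$ satisfies
$$
Dw=kfw+\mathcal R,\qquad m\mathcal R=-kfu+m_r(u_r+kf)+\Pi-\frac{u\,Dm}{m}.\tag{2.5}
$$
Let $M_R(r)=3\int_0^1R(\theta r)\theta^2d\theta$ be the mean of $R$ over the ball of radius $r$. Conservation of mass gives $D\ln M_R=-3f$. Consequently
$$
J:=\frac wr\,M_R^\kappa\qquad\text{satisfies}\qquad DJ=\frac{\mathcal R}{r}M_R^\kappa .\tag{2.6}
$$

**Remark 2.2.** Consider (1.2) with $\sigma=0$ and $0\le\lambda\le2\mu$, and suppose the density has a local minimum at the origin at all times. At the origin, $\psi/r\ge0$ and $\mathcal R/r\le0$. Hence $f(t,0)/m\le J(0,0)\rho(t,0)^{-\kappa}$. Since $\kappa\le0$, the function $f(t,0)$ is bounded above whenever $\rho(t,0)\le1$. As $\rho_t=-3f\rho$ at the origin, the density there cannot vanish in finite time.

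## 3. The profile

Note that $G_*=2/\kappa$. Put $H_*=G_*+3>9$, so that $\kappa H_*=1+k$. The polynomial $x^2-H_*x+2H_*$ equals $4$ at $x=2$ and $(1+k)(k-2)<0$ at $x=1+k$. Its smaller root $\gamma$ therefore satisfies
$$2<\gamma<1+k<3,\qquad c=2/\gamma .$$

Define $Q$ by
$$(\ln Q)'(\xi)=\xi M_Q(\xi)^{-\kappa},\qquad Q(0)=1.\tag{3.1}$$
Picard iteration in the variable $\xi^2$ gives a smooth function of $\xi^2$. It is global because $0\le(\ln Q)'\le\xi$. In this section a dot denotes $\xi\,d/d\xi$. Set
$$G=\dot Q/Q,\qquad H=3Q/M_Q,\qquad F=H_*/H-1,\qquad p=-\dot F/F .$$

**Lemma 3.1.** *We have $F(0)=2/(k-1)$ and*
$$\xi^2F''+(4+G)\xi F'+(1+k)GF=0.\tag{3.2}$$
*For $\xi>0$ we have $0<p<\min(G,\gamma)$. Moreover, with $\langle\xi\rangle=(1+\xi^2)^{1/2}$,*
$$
F\simeq\langle\xi\rangle^{-\gamma},\qquad G\simeq\frac{\xi^2}{\langle\xi\rangle^2},\qquad Q\simeq\langle\xi\rangle^{G_*},\qquad |G-G_*|+|p-\gamma|\lesssim F .
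$$
*As radial functions, $|\nabla^j\ln Q|+|\nabla^jF|/F\lesssim_j\langle\xi\rangle^{-j}$ for $j\ge1$.*

*Proof.* Since $G=\xi^2M_Q^{-\kappa}$ and $\dot M_Q/M_Q=H-3$,
$$\dot G=\kappa G(H_*-H)=\kappa GHF,\qquad \dot H=H(3+G-H).$$
Hence $\dot F=H_*-(1+F)(3+G)$, and differentiating gives (3.2). While $F>0$, these identities can be written as
$$
G_*-G=\frac{(H_*-p)F}{1+F},\qquad \dot p=p^2-3p+G(1+k-p).\tag{3.3}
$$

Near zero, $G\sim\xi^2$ and $p\sim\frac{1+k}5\xi^2$. So $F>0$ and $0<p<\min(G,\gamma)$ for small $\xi>0$. While these inequalities hold, $G<G_*$ and $\dot G>0$, and $F$ cannot vanish because $p$ is bounded. None of the other boundaries can be reached:

- at $p=0$, we have $\dot p>0$;
- at $p=\gamma$, we have $\dot p=(G-G_*)(1+k-\gamma)<0$;
- at $p=G$, we have $\dot p=(k-2)p<0<\dot G$.

The inequalities therefore hold for all $\xi>0$.

Now $F$ decreases, $H\ge3$, and $G$ is increasing and bounded. The equation for $G$ gives $\int_1^\infty F\,d\xi/\xi<\infty$. By (3.3), $v=(\gamma-p)/F$ satisfies
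$$\dot v=-(H_*-\gamma-2p)v+O(1).$$
Since $H_*-3\gamma>0$, the function $v$ is bounded. Thus $\gamma-p$ and $G_*-G$ are $O(F)$, and they are integrable against $d\xi/\xi$ at infinity. This gives the asymptotics of $F$ and $Q$. The derivative bounds follow because $(G,H,p)$ is a bounded solution of a polynomial system in the variable $\ln\xi$. ∎

**Lemma 3.2.** *Suppose $\tilde Q(0)=1$ and $(\ln\tilde Q)'=\xi M_{\tilde Q}^{-\kappa}(1+e(\xi))$ on $[0,\xi_*]$, where $|e|\le\eta$ and $\eta$ is sufficiently small. Then $(\ln\tilde Q)'=(1+O(\eta))(\ln Q)'$ on this interval, uniformly in $\xi_*$.*

*Proof.* The functions $X=\ln(\tilde Q/Q)$ and $Z=\ln(M_{\tilde Q}/M_Q)$ satisfy
$$\dot X=G\big((1+e)\exp(-\kappa Z)-1\big),\qquad \dot Z=H\big(\exp(X-Z)-1\big).$$
Since $|Z(\xi)|\le\sup_{[0,\xi]}|X|$, Gronwall's lemma gives $Y=(X,Z)=O(\eta)$ on any fixed interval $[0,\xi_1]$. For $\xi\ge\xi_1$ and $|Y|\le1$,
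$$\dot Y=\begin{pmatrix}0&-2\\H_*&-H_*\end{pmatrix}Y+O\big(\eta+\xi_1^{-\gamma}|Y|+|Y|^2\big).$$
The matrix has eigenvalues $-\gamma$ and $\gamma-H_*$, both negative. Fix $\xi_1$ large. A quadratic Lyapunov function then keeps $Y=O(\eta)$, which proves the claim. ∎

## 4. The bootstrap

Fix
$$d=5+G_*-2\gamma>5,\qquad \delta=\min\Big\{\frac1{400},\frac{\gamma-2}4\Big\},\qquad \beta=\frac\delta4 .$$
Section 7 will specify a number $K\ge2$ depending only on the system and $\bar R_i$. Given $K$, fix an integer $N>6$ with $3(K+3)/(N-3)\le\beta/10$. Finally take $\tau_0>0$ small.

Implicit constants may depend on $N$. They do not depend on $\tau_0$, on time, or on the parameter $\mathbf z^0$ introduced below. The symbol $o(1)$ denotes a quantity tending uniformly to zero with $\tau_0$.

### Variables

Put $m_0(t)=m(t,0)$ and define
$$
\tau=\tau_0-\int_0^tm_0,\qquad s=-\ln\tau,\qquad y=\frac r{\sqrt\tau},\qquad \ell^{-2}=\frac wr\Big|_{r=0},\qquad r_\ell=\sqrt{r^2+\ell^2}.
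$$
From now on $F,G,p$ are evaluated at $r/\ell$ unless another argument is shown. Define $g$ and $q$ by
$$
f=\mathsf Fg,\qquad \mathsf F=m_0\ell^{-\gamma}F,\qquad g=c\Big(\tau-\frac{r^2}{2d}\Big)+\tau q(s,y).\tag{4.1}
$$

Let $\mathcal H=L^2(\mathbb R_+,y^{d-1}e^{-y^2/4}dy)$ and
$$\mathcal A=\partial_y^2+\Big(\frac{d-1}y-\frac y2\Big)\partial_y+1 .$$
The quadratic form of $\mathcal A$ is $\|v\|_{\mathcal H}^2-\|v_y\|_{\mathcal H}^2$. The normalized Laguerre polynomials $e_j\propto L_j^{(d/2-1)}(y^2/4)$ form an orthonormal basis of $\mathcal H$, and $\mathcal Ae_j=(1-j)e_j$.

Fix a smooth cutoff $\chi$, equal to $1$ on $[0,\frac14]$ and $0$ on $[\frac12,\infty)$. Set $\tilde q=\chi(r)q$ and define $\mathbf z=(z_0,z_1,z_2)$ by
$$z_j=\tau^{-2\beta}(\tilde q,e_j)_{\mathcal H}\quad(j=0,1),\qquad z_2=\tau^{-\beta/2}\big(\ell^\gamma/\tau^2-1\big).$$

For high derivatives we use
$$\omega=\tau^c+\frac{r^2}{1+r^2},\qquad W_1=\big(\omega(1+F)\big)^N,\qquad W_2=\big(\omega(1+F(0))\big)^N,$$
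$$E=\sum_{i=1}^2\int W_i^2\Big(\tau^{-1}|\nabla^N\phi_i|^2+|\nabla^N\mathbf u_i|^2+\sigma_iR_i|\nabla^{N+1}\phi_i|^2\Big).$$

### Initial data

Let $\mathbf z^0$ lie in the closed unit ball of $\mathbb R^3$. For small $\tau_0$, there are unique $\ell_0>0$ and $q_0\in\operatorname{span}(e_0,e_1)$ for which the formulas above give $\mathbf z=\mathbf z^0$ at $\tau=\tau_0$. Let $g_0$ be given by (4.1), and put
$$\ell_1^{-2}=\ell_0^{-2}-\ell_0^{-\gamma}F(0)g_0(0).$$
Then $\ell_1/\ell_0=1+O(\tau_0^{2c-1})$. Take $\phi_2=\bar\phi_2$, $\mathbf u_2=0$ and
$$
\phi_1=\bar\phi_1+\chi(r/4)\ln\frac{Q(r/\ell_1)}{Q(1/\ell_1)},\qquad
\mathbf u_1=\chi(r/4)\,m_0\ell_0^{-\gamma}F(r/\ell_0)\,g_0\,x,\tag{4.2}
$$
where $m_0$ is computed from these densities. The choice of $\ell_1$ ensures that $\ell(0)=\ell_0$ and $\mathbf z(0)=\mathbf z^0$. On $r\ge\frac12$, the data and each of their derivatives are bounded uniformly in $\tau_0$.

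### Assumptions

We work on a time interval starting at $0$ on which $\tau>0$, $\ell$ is defined, and the following hold.

- **(B1)** $|\mathbf z|\le1$.
- **(B2)** $|q|\le\tau^\beta\langle y\rangle^{2+\delta}$ for $r\le1$.
- **(B3)** $|r\psi/G-1|\le\min\{\frac12,1-6/G_*\}$ for $r\le1$.
- **(B4)** $\|(\phi_1,\mathbf u_1)(t)-(\phi_1,\mathbf u_1)(0)\|_{H^3(r>1/2)}+\|(\phi_2-\bar\phi_2,\mathbf u_2,\sqrt{\sigma_2}\nabla\phi_2)\|_{H^4}\le1$.
- **(B5)** $E\le\tau^{-K}$.

They hold initially. Indeed, $|q_0|\lesssim\tau_0^{2\beta}\langle y\rangle^2$, and Lemma 3.1 gives (B3) and $E(0)\lesssim\tau_0^{-1}$.

**Proposition 4.1.** *If $\tau_0$ is small, (B2)–(B5) hold on this interval with their right sides halved. Moreover,*
$$\frac{d\mathbf z}{ds}=\operatorname{diag}\big(1+2\beta,\ 2\beta,\ 2+\tfrac\beta2\big)\mathbf z+o(1).\tag{4.3}$$

Sections 5–7 prove the proposition.

## 5. The density and the second phase

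### 5.1. Basic bounds

By (B1), $\ell\simeq\tau^c$. For $r\le1$, (B3) and (B4) give
$$\psi\simeq r/r_\ell^2,\qquad R\lesssim r_\ell^6,\qquad r_\ell^2\lesssim\omega\lesssim r_\ell .$$
In particular, $R$ increases on $[0,1]$. Therefore $(R_1,R_2)$ stays in a compact subset of $[0,\infty)\times(0,\infty)$ that is independent of $K$ and $N$. Hence $m_i\simeq1$ and $d\tau/dt\simeq-1$. All derivatives of $m_i$, $\pi_i$ and $R_i^{\Gamma-1}$ with respect to $(\phi_1,\phi_2)$ are bounded.

Since $\mathsf F\simeq r_\ell^{-\gamma}$, (B2) gives
$$|f|\lesssim(\tau+\tau^{-\beta}r^2)\,r_\ell^{-\gamma}\qquad(r\le1).$$
Using $\frac23<c<1-\beta$ and $\gamma<3$, we deduce
$$
r_\ell|f|\lesssim\tau^{c-1}\le\tau^{-1/3}\quad(r\le1),\qquad r_\ell^2|f|\lesssim\tau^{1/10}\quad(r\le2\tau^{1/8}).\tag{5.1}
$$
Together with (B4), these bounds give, on all of $\mathbb R^3$,
$$
(\omega+\sqrt{R_i})|\nabla\phi_i|+|\nabla m_i|\lesssim1,\qquad R\lesssim\omega^3,\qquad |\mathbf u_i|\lesssim\tau^{-1/3}.\tag{5.2}
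$$

On a ball of radius $\omega(x)/10$ about $x$, the weight $\omega$ is comparable to $\omega(x)$. Rescale this ball to unit size. The functions $\omega(x)\nabla\phi$ and $\tau^{1/3}\mathbf u$ are bounded there. By (B5), their derivatives of orders $N-1$ and $N$, respectively, have $L^2$ norm $O(\tau^{-(K+3)/2})$. The Gagliardo–Nirenberg inequality and the choice of $N$ give
$$
|\nabla^j\phi|+\tau^{1/3}|\nabla^j\mathbf u|\lesssim\tau^{-\beta/10}\omega^{-j},\qquad |\nabla^jR|\lesssim\tau^{-\beta}\omega^{3-j}\qquad(1\le j\le4).\tag{5.3}
$$
Since $\phi_2$ and $\mathbf u_2$ are bounded in $C^2$, it follows that
$$|\nabla^2m|+|\nabla^2\pi|\lesssim\tau^{-\beta},\qquad |Dm|+|m_t|\lesssim\tau^{-1/3-\beta},\qquad |m_0'|\lesssim1+\ell^6/\tau\lesssim1 .$$
Every radial function satisfies $|v_r|\le r|\nabla^2v|$. Apply this to $m$, $\pi$ and $\Delta R$, and use (5.1) and (5.3) in (2.5). We obtain
$$
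|m_r|\lesssim\tau^{-\beta}r,\qquad |\Pi|\lesssim\tau^{-\beta}\frac r{r_\ell^2},\qquad |\mathcal R|\lesssim\tau^{-3/4}\frac r{r_\ell^2}\qquad(r\le1).\tag{5.4}
$$

At the origin, (2.5) gives $-2\ell'/\ell=(k-1)f+\mathcal R/w$. Hence
$$a:=-\frac{\ell'}{\ell}=m_0\ell^{-\gamma}\tau\big(c+O(\tau^\beta)\big)\simeq\tau^{-1}.\tag{5.5}$$
Because $c\gamma=2$, the quantity $\zeta=\ell^\gamma/\tau^2-1$ satisfies $d\zeta/ds=2\zeta+O(\tau^\beta)$. This is the last component of (4.3).

### 5.2. Improvement of (B4)

Interpolating (B4) and (B5) bounds $(\phi_i-\bar\phi_i,\mathbf u_i)$ in $H^6(r>\frac12)$ by $C\tau^{-\beta/10}$. The equations then give
$$\|\partial_t(\phi_1,\mathbf u_1)\|_{H^3(r>1/2)}\lesssim\tau^{-\beta}.$$
Integrating in time shows that the first term in (B4) is $o(1)$.

Since $\|\omega^{-1}\|_{L^2(r<1)}\lesssim\tau^{-c/4}$, (5.3) gives $\|R_1-\bar R_1\|_{H^4}\lesssim\tau^{-1/3}$. Apply Lemma 2.1 to phase 2 with $W=1$ and $1\le n\le4$. By (B4) and the Moser inequalities, $\|\mathcal N\|\lesssim\tau^{-1/3}$. The transport commutators that occur have norm $O(1+\|\nabla^{n+1}\mathbf u_2\|)$.

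After absorbing terms into the dissipation, the sum of the energies in (2.2) and (2.3) has time derivative at most $C\tau^{-2/3}$. Also $\|\partial_t(\phi_2,\mathbf u_2)\|\lesssim1$ directly from the equations. Phase 2 starts at equilibrium, so the second term in (B4) is $O(\tau_0^{1/6})$.

### 5.3. Improvement of (B3)

**Lemma 5.1.** *For $r\le1$,*
$$|r\psi/G-1|\lesssim\min\{\tau_0,\ \tau+r^8\}^\delta .\tag{5.6}$$

*Proof.* In the region $r\le2\tau^{1/8}$, (2.6), (5.1) and (5.4) give
$$w=\psi\big(1+O(\tau^{1/10})\big),\qquad |D\ln J|\lesssim\tau^{-3/4}.\tag{5.7}$$
We also have the crude bound $|\partial_r\ln J|\lesssim\tau^{-4}$ there. It follows from (5.3) and the inequalities
$$w/r\gtrsim1,\qquad |(w/r)_r|\le|\nabla^2(\nabla\phi+\mathbf u/m)|,\qquad |\partial_r\ln M_R|\le\sup_{r\le1}|\psi|.$$

For $y\le1$ we have $f>0$ by (4.1). For $y\ge1$ and $r\le1$ we have $|f|\lesssim\tau^{-1/2-\beta}$. Thus the negative part of $f$ has time integral $o(1)$. A particle at $r\le\tau^{1/8}$ at time $t$ was therefore in $[0,2r]$ at all earlier times, and (5.7) applies along its path.

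Trace these particles back to the time at which $\tau$ had the value $\tau_1=\min\{\tau_0,\tau^{1/40}\}$. Along each path, $\ln J$ changes by $O(\tau_1^{1/4})$. At that earlier time, the oscillation of $\ln J$ on $[0,2\tau^{1/8}]$ is bounded as follows.

- If $\tau_1=\tau_0$, it is $O(\tau_1^{1/10})$ by (5.7), because $\psi M_R^\kappa/r$ is initially constant on $r\le1$.
- Otherwise it is $O(\tau^{1/8}\tau_1^{-4})=O(\tau^{1/40})$.

In both cases $J(t,r)=J(t,0)(1+O(\tau^\delta))$. By (5.7) and the definition of $\ell$,
$$\psi=\frac r{\ell^2}\Big(\frac{M_R}{R(t,0)}\Big)^{-\kappa}\big(1+O(\tau^\delta)\big)\qquad(r\le\tau^{1/8}).$$
Lemma 3.2 now gives (5.6) in this region.

For $\tau^{1/8}\le r\le1$, (5.3) gives $|r\psi_t|\lesssim\tau^{-1/3-\beta}r^{-3}\lesssim\tau^{-3/4}$. Integrate at fixed $r$ back to the time at which $\tau$ had the value $\tau_2=\min\{\tau_0,r^8\}$. At that time $r\psi=G_*+O(\tau_2^\delta)$, by the first part or by (4.2). The same therefore holds at time $t$. Since $G=G_*+O(\tau)$ in this region, (5.6) follows. ∎

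## 6. The velocity

### 6.1. The equation for $q$

Put $\tilde G=r(\psi+m_r/m)$. Equation (2.4) becomes
$$f_t+uf_r+f^2=m\Big(f_{rr}+\frac{4+\tilde G}rf_r+\frac{(1+k)\tilde G}{r^2}f\Big)+\frac\Pi r .$$
Substitute $f=\mathsf Fg$ and use (3.2). This gives
$$g_t=m\Big(g_{rr}+\frac Brg_r\Big)+Vg+\frac{\Pi}{r\mathsf F},$$
where
$$B=4+\tilde G-2p-\frac{ru}m,\qquad V=m\frac{(\tilde G-G)(1+k-p)}{r^2}-\frac{m_0'}{m_0}-a(\gamma-p)-(1-p)f .$$
With $\hat m=m/m_0$, we obtain
$$\mathcal Lq:=q_s-\hat m\Big(q_{yy}+\frac Byq_y\Big)+\frac y2q_y-q=\mathcal S,\tag{6.1}$$
$$\mathcal S=c\Big(1-\frac{\hat m(1+B)}d\Big)+\frac1{m_0}\Big(Vg+\frac\Pi{r\mathsf F}\Big).$$

Let $\bar B=4+G-2p$ and $\iota=\ell/\sqrt\tau$, so that $\tau^{1/2}\lesssim\iota\lesssim\tau^{1/6}$. By Lemma 3.1,
$$\bar B\ge4-\gamma>1,\qquad |\bar B-4|\lesssim\frac{r^2}{r_\ell^2},\qquad |\bar B-(d-1)|\lesssim\frac{\iota^2}{y^2+\iota^2}.\tag{6.2}$$
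Also $a|\gamma-p|\lesssim\iota^2r_\ell^{-2}$. Estimates (5.1), (5.4) and (5.6) therefore give:

- for $r\le\tau^{1/8}$, $\ |B-\bar B|\lesssim\tau^\delta r^2/r_\ell^2$ and $|V|\lesssim\tau^\delta r_\ell^{-2}$;
- for $\tau^{1/8}\le r\le1$, $\ |B-\bar B|\lesssim\tau^{1/6}y$ and $|V|\lesssim\tau^{-1/2}$.

Furthermore, $|g|\lesssim\tau\langle y\rangle^{2+\delta}$ and $|\Pi/(r\mathsf F)|\lesssim\tau^{-\beta}r_\ell^{\gamma-2}\lesssim\tau^\delta\langle y\rangle$. Thus, throughout $r\le1$,
$$
|\hat m-1|\lesssim\sqrt\tau\,y,\qquad |\hat m_y|\lesssim\sqrt\tau,\qquad |B-\bar B|\lesssim\tau^\delta\langle y\rangle,\qquad
|\mathcal S|\lesssim\tau^\delta\Big(\langle y\rangle^{2+\delta}+\frac1{y^2+\iota^2}\Big).\tag{6.3}
$$

### 6.2. A gradient bound

We claim that
$$|yq_y|\lesssim\tau^\beta\langle y\rangle^{3+\delta}\qquad(r\le\tfrac12).\tag{6.4}$$
Regard $h=\tau q$ as a smooth radial function on $\mathbb R^5$, in the variables $(t,r)$. It solves
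$$h_t=m\Delta_{\mathbb R^5}h+m\frac{B-4}rh_r+m_0\mathcal S,\qquad \frac{|B-4|}r\lesssim r_\ell^{-1}+\tau^{-1/3}.$$
At a given point, take the backward parabolic cylinder of radius $r_1=\frac1{10}\min\{r_\ell,\sqrt\tau\}$. On it, $\tau$, $r_\ell$ and $\langle y\rangle$ are comparable to their values at that point. After rescaling to unit size, the drift is bounded, and the leading coefficient is uniformly positive and Lipschitz.

The interior $W^{2,1}_8$ estimate [14, Chapter IV] and Sobolev embedding give
$$r_1|h_r|\lesssim\sup|h|+r_1^2\sup|\mathcal S|\lesssim\tau^{1+\beta}\langle y\rangle^{2+\delta}.$$
If the cylinder meets $t=0$, the estimate also contains the scaled $C^2$ norm of $h(0)$. This norm is $O(\tau^{1+2\beta}\langle y\rangle^2)$. Since $r/r_1\lesssim\langle y\rangle$, (6.4) follows.

For $r\le\frac12$ we now have
$$\mathsf F\big(|g-c\tau|+|rg_r|\big)\lesssim r_\ell^{-\gamma}\big(r^2+\tau^{1+\beta}\langle y\rangle^{3+\delta}\big)\lesssim\tau^{\beta-1}.$$
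Combine this with (5.5), and use (B4) for $r\ge\frac12$. Uniformly on $\mathbb R^3$,
$$f=aF+O(\tau^{\beta-1}),\qquad u_r=a(1-p)F+O(\tau^{\beta-1}).\tag{6.5}$$

### 6.3. The spectral estimate

Write $\tilde q_s=\mathcal A\tilde q+\mathcal E$. Apart from cutoff terms,
$$\mathcal E=\chi\Big[(\hat m-1)q_{yy}+(\hat mB-d+1)\frac{q_y}y+\mathcal S\Big].$$
The cutoff terms involve only $q$ and $q_y$ and are supported in $y\ge\frac14\tau^{-1/2}$. They are exponentially small in $\mathcal H$.

By (6.2) and (6.3), $|\hat mB-d+1|\lesssim\tau^\delta\langle y\rangle+(\iota/y)^{1/2}$. By (6.4), the last two terms in the bracket are therefore $O(\tau^\delta(y^{-5/2}+\langle y\rangle^3))$. Their $\mathcal H$ norm is $O(\tau^\delta)$ because $d>5$. In the first term we integrate by parts and use (6.3) and (6.4). Altogether,
$$|(\mathcal E,v)_{\mathcal H}|\lesssim\tau^\delta\big(\|v\|_{\mathcal H}+\|v_y\|_{\mathcal H}\big).$$
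Taking $v=e_0,e_1$ gives the first two components of (4.3).

Let $q^\perp$ be the projection of $\tilde q$ orthogonal to $e_0,e_1$. Since $\|q^\perp_y\|_{\mathcal H}^2\ge2\|q^\perp\|_{\mathcal H}^2$, taking $v=q^\perp$ gives
$$\frac d{ds}\|q^\perp\|_{\mathcal H}^2\le-\|q^\perp\|_{\mathcal H}^2+C\tau^{2\delta}.$$
Initially $q^\perp$ is exponentially small, so $\|q^\perp\|_{\mathcal H}\lesssim\tau^\delta$. By (B1), $\|\tilde q\|_{\mathcal H}\lesssim\tau^{2\beta}$. Interpolation with (6.4) gives, for any fixed $0<y_0<y_1$,
$$|q|\le C_{y_0,y_1}\tau^{3\beta/2}\qquad(y_0\le y\le y_1).\tag{6.6}$$

### 6.4. Improvement of (B2)

Take $y_0=\delta/4$. On $0<y\le y_0$, use the barrier
$$v_1=\tfrac14\tau^\beta\big(2-(y/y_0)^\delta\big).$$
There $B\ge1$ and $\hat m\ge\frac12$, so
$$\mathcal Lv_1\ge\tfrac14\tau^\beta\big(\tfrac12\delta^2y_0^{-\delta}y^{\delta-2}-3\big)\gtrsim\tau^\beta y^{\delta-2}.$$
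On the other hand, $|\mathcal S|\lesssim\tau^\delta\iota^{-\delta}y^{\delta-2}\lesssim\tau^{2\beta}y^{\delta-2}$. We have $|q|\le v_1$ initially, and also at $y=y_0$ by (6.6). The functions $\pm q-v_1$ have slope $+\infty$ at $y=0$, so they have no maximum there. The maximum principle gives $|q|\le v_1\le\frac12\tau^\beta$.

On $y_1\le y\le\tau^{-1/2}$, use $v_2=\frac12\tau^\beta y^{2+\delta}$. For large fixed $y_1$ and small $\tau_0$,
$$\mathcal Lv_2=\big(\beta+O(y^{-2}+\tau^\delta)\big)v_2>|\mathcal S|.$$
We have $|q|\le v_2$ initially and at $y=y_1$. At $r=1$, (B4) gives $|\tau q|\lesssim1$, whereas $\tau v_2=\frac12\tau^{-\beta}$. The maximum principle gives $|q|\le v_2$. Together with (6.6), this improves (B2).

## 7. High derivatives

We prove that
$$\frac{dE}{dt}\le\frac{K_0}\tau E+C\tau^{-2}.\tag{7.1}$$
In this section $K_0$ denotes constants that are **independent of $N$ and $K$**. We apply Lemma 2.1 to each phase with $n=N$ and $W=W_i$, multiplying (2.2) by $\tau^{-1}$. Put
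$$\mathcal D^2=\sum_i\|W_i\nabla^{N+1}\mathbf u_i\|^2.$$
By (6.5) and (B4), for small $\tau_0$ we have $|\nabla\mathbf u_1|\le K_0/\tau$ and $|\nabla\mathbf u_2|\lesssim1$.

**Leading transport terms.** Let $\Lambda_i$ be the least eigenvalue of $\mathbb D\mathbf u_i$. In $\nabla^n\phi_i\cdot[\nabla^n,\mathbf u_i\cdot\nabla]\phi_i$, the terms with exactly one derivative on $\mathbf u_i$ sum to at least $n\Lambda_i|\nabla^n\phi_i|^2$.

We have $D_i\ln\omega\le2|\mathbf u_i|\omega^{-1/2}\lesssim\tau^{-5/6}$. By (6.5),
$$D_1\ln(1+F)=-\frac{pF}{1+F}(f+a)=-apF+\frac{o(1)}\tau,\qquad \Lambda_1\ge a(1-p)F-\frac{o(1)}\tau .$$
Since $aF\ge0$, it follows for both phases that
$$D_i\ln W_i-N\Lambda_i\le o(1)/\tau .$$
Thus the leading commutator terms, together with the terms containing $D_i\ln W_i$, contribute at most $K_0E/\tau$.

Also $\partial_tW_i\le0$. The terms in (2.2) containing $\operatorname{div}\mathbf u_i$ or $\operatorname{div}U$, and the derivative of $\tau^{-1}$, contribute at most $K_0E/\tau+\frac14c_0\mathcal D^2$.

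**Product estimates.** Call an expression $Y$ *negligible* if, for each $\eta>0$ and all sufficiently small $\tau_0$,
$$\|\omega^NY\|\le\eta\big(\mathcal D+\sqrt{E/\tau}\big)+C_\eta/\tau .$$
Cover $\mathbb R^3$, with bounded overlap, by balls $\mathcal B$ of radius $\omega_{\mathcal B}/10$, where the subscript denotes the value at the centre. By (5.2), both $\omega$ and $R_i$ are comparable to constants on each ball. Put
$$X_n(v)=\sum_{j\le n}\omega_{\mathcal B}^j\|\nabla^jv\|_{L^2(\mathcal B)}.$$
If the functions $v_l$ are uniformly bounded and $\sum j_l=n\ge1$, the Gagliardo–Nirenberg and Hölder inequalities give
$$
\omega_{\mathcal B}^n\Big\|\prod_l\nabla^{j_l}v_l\Big\|_{L^2(\mathcal B)}\lesssim\prod_lX_n(v_l)^{j_l/n}.\tag{7.2}
$$
For $n=0$, the left side is bounded by a constant times the $L^2$ norm of any one factor. We also have
$$X_{n-1}(v)\le\eta\,\omega_{\mathcal B}^n\|\nabla^nv\|_{L^2(\mathcal B)}+C_\eta\|v\|_{L^2(\mathcal B)}.\tag{7.3}$$

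We apply these inequalities to $\tau\nabla\mathbf u_i$, $\omega_{\mathcal B}\nabla\phi_i$ and $\sqrt{R_{i,\mathcal B}}\nabla\phi_i$. These functions are uniformly bounded, and so are the square sums of their $L^2(\mathcal B)$ norms. Each local estimate below is squared and summed over the balls. We omit phase indices.

*(a) Monomials $\nabla^{j_0+1}\mathbf u\prod_{l=1}^\nu\nabla^{j_l+1}\phi$ with $\nu\ge1$ and $\sum_{l\ge0}j_l=N-\nu$.* Each factor may belong to either phase. These monomials are negligible, except for $\nabla\mathbf u\,\nabla^N\phi$.

Indeed, (7.2) bounds the weighted local norm by $C\tau^{-1}$ times a geometric mean of $X_{N-\nu}(\tau\nabla\mathbf u)$ and $X_{N-\nu}(\omega_{\mathcal B}\nabla\phi)$. If $\nu\ge2$, apply (7.3) to both. If $\nu=1$ and $j_0\ge1$, use Young's inequality to put a small coefficient on the second, and apply (7.3) to the first.

*(b) Monomials $R\prod_{l=1}^\nu\nabla^{j_l+1}\phi$ with $\nu\ge2$ and $\sum j_l=N+2-\nu$, for a phase with $\sigma>0$.* Use $\sqrt{R_{\mathcal B}}\nabla\phi$ for two factors and $\omega_{\mathcal B}\nabla\phi$ for the others. The weighted norm is $O(\sqrt E+1)$, so these are negligible.

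*(c) Pressure and convection.* By (7.2), the pressure terms in $\mathcal N$ have weighted norm $O(\sqrt E+1)$. Applying (7.2) to $\tau^{1/3}\mathbf u$ gives
$$\|\omega^N\nabla^{N-1}(\mathbf u\cdot\nabla\mathbf u)\|\lesssim\tau^{-1/3}\sqrt E+\tau^{-2/3}.$$
Both are negligible.

*(d) The remaining commutator terms in (2.3), for a phase with $\sigma>0$.* For $2\le j\le N+1$, (7.2) and Young's inequality give
$$\|\omega^N\sqrt R\,\nabla^j\mathbf u\,\nabla^{N+2-j}\phi\|\le\eta\sqrt E/\tau+C_\eta(\mathcal D+1/\tau).$$
In (2.3), these norms are multiplied by $O(\sqrt E)$.

**Collecting terms.** Cases (a)–(c) cover the rest of the commutator in (2.2). They also cover all of $\mathcal N$, except for the terms $\nabla\mathbf u_i\nabla^N\phi_j$. The coefficients of these terms are $m_i$ and its first derivatives with respect to $(\phi_1,\phi_2)$, with no combinatorial factor. For $i=1$ they contribute at most $K_0E/\tau$, because $W_1\le W_2$. For $i=2$ they are negligible, because $\nabla\mathbf u_2$ is bounded.

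Finally, the weights satisfy $b_1\lesssim\omega^{-1/2}+r_\ell^{-1}$ and $b_2\lesssim\omega^{-1/2}$. Hence $b_i+|\nabla m_i|\lesssim\omega^{-1}$, and $(b_i+|\nabla m_i|)\nabla^N\mathbf u_i$ is negligible by (7.3). Also $R_ib_i^2\lesssim\tau^{-c}$, so the term $\sigma^2\|WbR\nabla\Phi\|^2$ is $O(\tau^{-c}E)=o(1)E/\tau$.

Choose $\eta$ small in terms of $N$, and then choose $\tau_0$ small. The negligible terms and those in (d) contribute at most $\frac14c_0\mathcal D^2+E/\tau+C\tau^{-2}$. This proves (7.1).

In the variable $s$, (7.1) reads $dE/ds\le K_1E+C\tau^{-1}$, where $K_1\ge0$ is independent of $N$ and $K$. We now fix $K=K_1+2$. Then $\frac d{ds}(\tau^KE)\le C\tau$. Since $E(0)\lesssim\tau_0^{-1}$, we obtain $\tau^KE\lesssim\tau_0$. This improves (B5) and completes the proof of Proposition 4.1. ∎

## 8. Proof of Theorems 1 and 2

**Choice of the data.** For each $\mathbf z^0$ in the closed unit ball, let $t_*(\mathbf z^0)$ be the supremum of the times up to which the solution exists and the assumptions of Section 4 hold. It is finite because $d\tau/dt\simeq-1$.

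Suppose that, for every $\mathbf z^0$, the limit of $\tau$ at $t_*$ is positive. The bootstrap assumptions then bound the $H^N$ norm, so the solution continues past $t_*$. By Proposition 4.1, (B2)–(B5) hold strictly at $t_*$. Hence $|\mathbf z(t_*)|=1$.

By (4.3), $d|\mathbf z|^2/ds>0$ whenever $|\mathbf z|=1$. This transversality and continuous dependence on the data make $t_*$ continuous in $\mathbf z^0$. They also give $t_*=0$ when $|\mathbf z^0|=1$. The map $\mathbf z^0\mapsto\mathbf z(t_*)$ is then a continuous retraction of the ball onto its boundary, contradicting Brouwer's theorem.

For some $\mathbf z^0$, therefore, the assumptions hold on an interval $[0,T)$ with $T<\infty$ and $\tau\to0$ as $t\to T$.

**Behaviour of the solution.** Since $m_0$ is Lipschitz and bounded below, $\tau\sim m_0(t)(T-t)$. Assertion 1 was proved in §5.1.

By Lemma 5.1,
$$\int_0^1\Big|\psi-\frac Gr\Big|\,dr\lesssim\tau^\delta|\ln\tau|+\int_0^1r^{8\delta-1}dr\lesssim1 .$$
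Also $R(t,1)\simeq1$. Hence, for $r\le1$,
$$R(t,r)\simeq\frac{Q(r/\ell)}{Q(1/\ell)}\simeq r_\ell^{G_*}.$$
This is assertion 2, since $\ell\simeq(T-t)^c$ and $\alpha^+=R^+/\rho^+$.

The upper bound in assertion 3 follows from (5.1) and (B4). The lower bound follows from (6.5) at $r=\ell$. Finally, $\operatorname{div}\mathbf u(t,0)=3f(t,0)$ and $3F(0)=G_*$. Thus (B1), (5.5) and (6.5) give $(T-t)\operatorname{div}\mathbf u(t,0)\to cG_*$.

**Smallness of the data.** The data (4.2) are at equilibrium for $r\ge2$. By Lemma 3.1, they satisfy
$$|\nabla^jR_1|\lesssim1\quad(j\le2),\qquad |\mathbf u_1|+|\nabla\mathbf u_1|\lesssim r_\ell^{-\gamma/2}.$$
Since $\gamma<3$, the perturbation is bounded in $H^2\times H^1$. The bound is independent of $\tau_0$ and of the pressure terms $\pi_i,A_i$.

For $0<L<1$, apply the construction to (2.1) with $(\pi_i,A_i)$ replaced by $L^2(\pi_i,A_i)$. Then
$$R_i(t/L^2,x/L),\qquad L^{-1}\mathbf u_i(t/L^2,x/L)$$
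solve the original system and satisfy assertions 1–3. Their initial perturbation has norm $O(L^{1/2-\vartheta})$ in $H^{1+\vartheta}\times H^\vartheta$. Taking $L$ small proves both theorems. ∎
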